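\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{remark}{Remark}
\newcommand{\Chat}{\widehat{\mathbb C}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\length}{length}

\title{Hyperbolic area and wandering exposed Julia components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof of Zeng's theorem that a wandering Julia
component of a rational map is a single point whenever it meets the
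boundary of a Fatou domain. The proof uses neither the enhanced nest
nor the Kahn--Lyubich Covering Lemma, and it does not distinguish
between types of critical recurrence. A counting argument produces
puzzle pieces whose return times are comparable to their depths, and
the Gauss--Bonnet formula gives complex bounds for these pieces.
The polynomial case is obtained along the way, not assumed.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $f:\Chat\to\Chat$ be a rational map of degree at least two.
The connected components of its Julia set, called Julia components,
are mapped onto one another by $f$. Such a component $J$ is
\textbf{wandering} if $J,f(J),f^2(J),\ldots$ are all different.
It is \textbf{exposed} if $J\cap\partial\Omega\ne\varnothing$ for some
Fatou domain $\Omega$. We give a new proof of the following theorem
of Zeng~\cite{Zeng}.

\begin{theorem}\label{thm:main}
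Let $f$ be a rational map of degree at least two. If a Julia component
of $f$ is both wandering and exposed, then it consists of a single point.
\end{theorem}

When $f$ is a polynomial, the basin of infinity makes every Julia
component exposed. In that case the theorem is the main part of the
Branner--Hubbard conjecture. It was proved for cubic polynomials
in~\cite{BH}, and in all degrees by Kozlovski and van Strien~\cite{KS}
and by Qiu and Yin~\cite{QY}. For rational maps, earlier results are due
to Pilgrim and Tan~\cite{PT} in the geometrically finite case, to
Cui, Peng, and Tan~\cite{CPT} on the topology of wandering components,
and to Gao, Xu, and Yang~\cite{GXY} under a nonrecurrence hypothesis.
Exposure cannot be omitted, as McMullen's examples with wandering
Jordan curves show~\cite{McMullen}.

The proofs in \cite{KS,QY,Zeng} share a common plan. One first sorts
the critical orbits by their recurrence. In the persistently recurrent
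case, one builds the enhanced nest of Kozlovski, Shen, and
van Strien~\cite{KSS} and bounds its moduli with the Covering Lemma of
Kahn and Lyubich~\cite{KL}. For rational maps the pullbacks of a disk
may have holes, and Zeng derives a suitable covering lemma from the
Quasi-Additivity Law of~\cite{KL}. Drach~\cite{Drach} has since proved
the Covering Lemma for disks by means of hyperbolic area. That
simplifies the analytic input, but it does not replace the nest.

Our proof needs none of these steps. We follow the orbit
$J_k=f^k(J_0)$ of the given component through a puzzle. For a piece
$P$, let $w(P)$ be the supremum of the capacities $1/\operatorname{mod}$
of the components $J_k\subset P$ relative to $P$. It is enough to bound
$w(P)$ for some arbitrarily deep pieces $P$. This is immediate if the
orbit makes arbitrarily long excursions from a fixed piece $Q$.
Otherwise we argue in three steps.
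\begin{enumerate}
\item The number of pieces of depth $n$ that the orbit visits
infinitely often is eventually strictly increasing in $n$. Hence there
are pieces $P$ of arbitrarily large depth $n$ whose visits are more
than $n/3$ apart.
\item Pull $P$ back along the orbit, from one visit to the first visit
at least $2n$ steps later. The resulting domain $S\subset P$ has bounded
degree over $P$, and its images have bounded overlap. A number of them
proportional to $n$ lie in a fixed compact part of $Q$. Removing the
critical values of $f^{2n}$ from $Q$ gives this part hyperbolic area
$O(n)$. So one of the images has bounded area, and therefore $S$ has
bounded hyperbolic area in $P$.
\item A length--area estimate then gives
$w(P)\le C\bigl(1+\sqrt{w(P)}\bigr)$, which bounds $w(P)$.
\end{enumerate}

Several ingredients come from earlier work. The comparison of the
hyperbolic area of an orbit with a number of punctures is the idea of
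Ye's proof of Sullivan's theorem~\cite{Ye}; see also~\cite{DPU,PRW}.
Its use to estimate moduli is due to Drach~\cite{Drach}, and the two
lemmas of Section~\ref{sec:estimates} are variants of estimates
in~\cite{Drach,Ye}. Spreading a degeneration along an orbit is a
principle of Kahn and Lyubich~\cite{KL}. Step~(1) adapts the
Morse--Hedlund argument on the complexity of sequences~\cite{MH}.
The reduction to an invariant basin and the use of a puzzle in $\Chat$,
pulled back from an absorbing set, follow~\cite{Zeng}. What we add is
the choice of pieces in~(1) and the averaging over many iterates
in~(2), which together give the bound in a single step.
All of these ingredients are proved below in the form we need.
From the dynamics of rational maps we assume only Sullivan's theorem
and textbook facts, chiefly the classification of periodic Fatou domains.

\noindent Section~\ref{sec:puzzle} constructs the puzzle and bounds the
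degrees of pullbacks. Section~\ref{sec:return} finds the pieces with
long return times. Section~\ref{sec:estimates} contains the two
analytic lemmas. Section~\ref{sec:bounds} proves the complex bounds
and Theorem~\ref{thm:main}.

\section{The puzzle and its proper pullbacks}\label{sec:puzzle}

In this section we pass to an invariant basin and construct a puzzle
around the wandering orbit. We use three classical facts.
For the first two, see \cite[Chapters~V and~VI]{Newman}; for the third,
see \cite[Lemma~5.7.2]{Beardon}.
\begin{enumerate}
\item[(T1)] Two points in different components of a compact set
$Y\subset\Chat$ are separated by a Jordan curve disjoint from $Y$.
\item[(T2)] If a compact set $Y\subset\Chat$ separates two points of
$\Chat\setminus Y$, then some component of $Y$ separates them.
\item[(T3)] The preimage of a continuum under a nonconstant rational map
has finitely many components, and each is mapped onto the continuum.
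\end{enumerate}

\begin{lemma}\label{lem:reduction}
It is enough to prove Theorem~\ref{thm:main} for a component that meets
the boundary of an invariant attracting or parabolic Fatou domain.
\end{lemma}

\begin{proof}
Let $J$ be a wandering component meeting $\partial\Omega'$, where
$\Omega'$ is a Fatou domain. Then $f^k(J)$ meets $\partial f^k(\Omega')$
for every $k$. By Sullivan's theorem~\cite{Sullivan}, some
$\Omega=f^m(\Omega')$ is periodic, say of period $q$. The boundary of
$\Omega$ meets the infinitely many Julia components $f^{m+kq}(J)$.
The boundary of a Siegel disk or a Herman ring has at most two
components, so $\Omega$ is attracting (possibly superattracting) or
parabolic~\cite[\S16]{Milnor}. Now replace $f$ by $f^q$ and $J$ by
$f^m(J)$. If $f^m(J)$ is a point, then $J$ is finite and connected,
hence a point.
\end{proof}

For the rest of the paper, $\Omega$ is such a domain, $p$ is its
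attracting or parabolic fixed point, and $J_0$ is a wandering Julia
component containing a point $x_0\in\partial\Omega$. Set
\[
 J_k=f^k(J_0),\qquad x_k=f^k(x_0)\in J_k\cap\partial\Omega .
\]
No $J_k$ contains $p$, since the $J_k$ are pairwise disjoint. We also set
\[
 R=\deg f,\qquad b=2R-2,\qquad \Delta=R^b.
\]
Thus $f$ has at most $b$ critical values.

\begin{lemma}\label{lem:separation}
Two points of $\partial\Omega$ in different Julia components are
separated by a Jordan curve in $\Omega$.
\end{lemma}

\begin{proof}
By (T1), they are separated by a Jordan curve in the Fatou set. Both
sides of the curve meet $\Omega$. Hence the curve meets $\Omega$, and so
it lies in $\Omega$.
\end{proof}

\subsection{The construction of the puzzle}

Fix a Jordan domain $U\subset\Omega$ such that $f(U)\subset U$,
$\overline U\subset\Omega\cup\{p\}$, and each compact subset of $\Omega$
is mapped into $U$ by some iterate of $f$. We may take a small disk
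about $p$ in the attracting case, and a petal in the parabolic
case~\cite[\S\S8--10]{Milnor}.

The next lemma lets us work away from a parabolic point. Its proof
follows that of \cite[Lemma~3.1]{Zeng}.

\begin{lemma}\label{lem:limit}
If $\Omega$ is parabolic, then the sequence $(x_k)$ has a limit point
outside the Julia component of $p$.
\end{lemma}

\begin{proof}
The compact sets $F_n=f^{-n}(\Chat\setminus U)$ decrease and contain the
Julia set, and their intersection avoids $\Omega$. Let $G_n$ be the
component of $F_n$ containing $p$. Choose $m$ so that each point of the
finite set $f^{-1}(p)\cap G_m$ belongs to every $G_n$.

Suppose that $x_k\in G_m$ for all $k\ge k_0$. We show by induction on
$n\ge m$ that $x_k\in G_n$ for all $k\ge k_0$. Assume this for $n$, fix
$k\ge k_0$, and let $E$ be the component of $f^{-1}(G_n)$ containing
$x_k$. Since $E\subset F_{n+1}\subset F_m$, we have $E\subset G_m$.
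By (T3), $E$ contains a preimage of $p$, and this preimage lies in
$G_{n+1}$ by the choice of $m$. Hence $x_k\in E\subset G_{n+1}$.
It follows that the continuum $\bigcap_nG_n$ contains $x_{k_0}$ and
$x_{k_0+1}$. It also avoids $\Omega$, which contradicts
Lemma~\ref{lem:separation}.

Thus infinitely many $x_k$ lie in $F_m\setminus G_m$. This set is compact
by (T3), and it is disjoint from the Julia component of $p$.
\end{proof}

\begin{lemma}\label{lem:core}
There is a continuum $X$ with $U\subset X\subset\Omega\cup\{p\}$ and
$f(X)\subset X$ that has the following properties.
\begin{enumerate}
\item The set $f^{-n}(X)\cap\Omega$ is connected for every $n\ge0$.
\item Some component $Q$ of $\Chat\setminus X$ satisfies
$\partial Q\subset\Omega$ and contains $J_k$ for infinitely many $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in\partial\Omega$ be a limit point of $(x_k)$. In the parabolic
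case, use Lemmas~\ref{lem:limit} and~\ref{lem:separation} to choose $x$
together with a Jordan curve $\gamma\subset\Omega$ separating $x$ from
$p$. Fix $a\in U$. Choose a compact path connected set $E\subset\Omega$
containing $a$, the finite set $f^{-1}(a)\cap\Omega$, and, in the
parabolic case, $\gamma$. Set
\[
 X=\overline U\cup\bigcup_{j\ge0}f^j(E).
\]
Every $f^j(E)$ meets $U$, and all but finitely many lie in $U$.
So $X$ is a forward invariant continuum and $X\cap\Omega$ is path connected.

For (1), the sets $Y_n=f^{-n}(X)\cap\Omega$ increase with $n$. Suppose that
$Y_n$ is path connected, and let $z\in Y_{n+1}$. Join $f(z)$ to $a$ by a
path in $Y_n$, and lift it under the branched covering
$f:\Omega\to\Omega$ to a path starting at $z$. The lift lies in
$Y_{n+1}$ and ends in $f^{-1}(a)\cap\Omega\subset Y_0$.
Hence $Y_{n+1}$ is path connected.

For (2), let $Q$ be the component of $\Chat\setminus X$ containing $x$.
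It contains infinitely many $x_k$. It contains the corresponding $J_k$,
because these avoid $X$. Finally,
$\partial Q\subset X\subset\Omega\cup\{p\}$, and in the parabolic case
$\gamma$ separates $Q$ from $p$, so that $p\notin\partial Q$.
\end{proof}

We fix $X$ and $Q$ from now on.

\begin{definition}\label{def:puzzle}
Let $X_n$ be the component of $f^{-n}(X)$ containing $X$.
The components of $\Chat\setminus X_n$ are the \textbf{pieces} of
\textbf{depth} $n$. The piece of depth $n$ containing $J_k$ is denoted by
$P_n(J_k)$. An integer $k\ge0$ is a \textbf{visit} to a piece $P$ if
$J_k\subset P$.
\end{definition}

The piece $P_n(J_k)$ exists because $J_{k+n}$ avoids $X$. Since the $X_n$
are increasing continua, pieces are simply connected hyperbolic domains,
and of two pieces that meet, the deeper lies in the other.
Lemma~\ref{lem:core}(1) gives
\begin{equation}\label{eq:basin}
 f^{-n}(X)\cap\Omega\subset X_n .
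\end{equation}
In particular, each compact subset of $\Omega$ lies in $X_n$ for all
large $n$. Apply this to a compact neighborhood of $\partial Q$ in
$\Omega$. We obtain a compact set $K\subset Q$ and an integer $n_1$ such that
\begin{equation}\label{eq:compact}
 \text{every piece of depth at least $n_1$ contained in $Q$ lies in $K$.}
\end{equation}

\subsection{Proper pullbacks and their degrees}

If $k+t$ is a visit to a piece $P$, the \textbf{pullback} of $P$ along
$J_k,\ldots,J_{k+t}$ is the component $S$ of $f^{-t}(P)$ containing $J_k$.
The map $f^t:S\to P$ is proper. The domain $S$ need not be a piece, as it
may have holes. The next lemma shows that the orbit does not enter them.

\begin{lemma}\label{lem:markov}
Let $S$ be the pullback of $P_n(J_{k+t})$ along $J_k,\ldots,J_{k+t}$.
Then $S\subset P_{n+t}(J_k)$, and every $J_l$ contained in $P_{n+t}(J_k)$
is contained in $S$. In particular,
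\begin{equation}\label{eq:markov}
 P_{n+t}(J_k)=P_{n+t}(J_l)\quad\Longrightarrow\quad
 P_n(J_{k+t})=P_n(J_{l+t}).
\end{equation}
\end{lemma}

\begin{proof}
The domain $S$ is a component of the complement of $Y=f^{-t}(X_n)$.
The set $f^t(X_{n+t})$ is a connected subset of $f^{-n}(X)$ meeting $X$,
so it lies in $X_n$. Therefore
\[
 X_{n+t}\subset Y\subset f^{-(n+t)}(X).
\]
This shows that $X_{n+t}$ is a component of $Y$ and that
$S\subset P_{n+t}(J_k)$.

Now let $J_l\subset P_{n+t}(J_k)$, so that $X_{n+t}$ does not separate
$x_k$ from $x_l$. By \eqref{eq:basin}, every other component of $Y$ avoids
the connected set $\Omega\cup J_k\cup J_l$, so it does not separate these
points either. By (T2), $x_l\in S$, and hence $J_l\subset S$.
\end{proof}

The following is the usual degree bound for first entries
(compare~\cite{KSS,Zeng}), stated for any number of visits.

\begin{lemma}\label{lem:degree}
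Let $S$ be the pullback of a piece $P$ along $J_k,\ldots,J_{k+t}$.
Suppose that $P$ has at most $M$ visits in $[k,k+t]$. Then no point
belongs to more than $M$ of the sets $f^j(S)$, $0\le j\le t$, and
\[
 \deg\bigl(f^j:S\to f^j(S)\bigr)\le\Delta^M\qquad(0\le j\le t).
\]
\end{lemma}

\begin{proof}
Let $n$ be the depth of $P$, and set $V_j=P_{n+t-j}(J_{k+j})$.
The set $f^j(S)$ is the pullback of $P$ along $J_{k+j},\ldots,J_{k+t}$,
so $f^j(S)\subset V_j$ by Lemma~\ref{lem:markov}.

Suppose that $V_{j_1},\ldots,V_{j_r}$ have a common point, where
$j_1<\cdots<j_r$. For each $s$ we have
$J_{k+j_1}\subset V_{j_1}\subset V_{j_s}$. By \eqref{eq:markov},
$k+j_1+t-j_s$ is then a visit to $P$. These are $r$ different visits in
$[k,k+t]$, so $r\le M$. This proves the first assertion.

It also shows that $V_j$ contains a critical value of $f$ for at most $bM$
indices $j$. For any other $j\ge1$, the map $f$ is injective on each
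component of $f^{-1}(V_j)$, because $V_j$ is simply connected. Thus $f$ is
injective on $f^{j-1}(S)$. Each of the remaining steps has degree at most
$R$, and $R^{bM}=\Delta^M$.
\end{proof}

\section{Pieces with long return times}\label{sec:return}

In this section we find pieces whose return times are comparable to their
depths. Throughout the section we assume the following condition.

\begin{definition}\label{def:gaps}
The orbit has \textbf{bounded gaps} if there is an integer $g\ge1$ such
that any $g$ consecutive nonnegative integers include a visit to $Q$.
\end{definition}

Under this condition, for given $n$, each $J_k$ lies in a component of
$f^{-t}(Q)$ for some $t$ with $n\le t<n+g$. There are finitely many such
components. By Lemma~\ref{lem:markov}, the one containing $J_k$ lies in
$P_n(J_k)$. So only finitely many pieces of depth $n$ are visited.

Call a piece \textbf{essential} if it has infinitely many visits, and let
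$N(n)$ be the number of essential pieces of depth $n$. For each $n$, the
piece $P_n(J_k)$ is essential for all large $k$. Every essential piece of
depth $n$ contains one of depth $n+1$, so $1\le N(n)\le N(n+1)$.

\subsection{Counting essential pieces}

The next lemma is an analogue of the Morse--Hedlund theorem~\cite{MH}.
A similar induction on the depth occurs in \cite[Lemma~A.2]{Zeng}.

\begin{lemma}\label{lem:complexity}
There is an integer $n_0\ge0$ such that $N(n+1)>N(n)$ for all $n\ge n_0$.
\end{lemma}

\begin{proof}
Call a critical value of $f$ \emph{active} if it lies in an essential
piece of every depth. Any other critical value lies in no essential piece
of large depth. Choose $n_0$ so that every critical value in an essential
piece of depth at least $n_0$ is active.

Suppose that $N(n+1)=N(n)$ for some $n\ge n_0$. Then each essential piece
of depth $n$ contains just one essential piece of depth $n+1$. Choose
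$k_0$ so that $P_{n+1}(J_k)$ is essential for all $k\ge k_0$. We claim
that, for every $m\ge n$ and all $k,l\ge k_0$,
\begin{equation}\label{eq:nosplit}
 P_m(J_k)=P_m(J_l)\quad\Longrightarrow\quad P_{m+1}(J_k)=P_{m+1}(J_l).
\end{equation}
This holds for $m=n$. Assume it for some $m\ge n$, and let $k,l\ge k_0$
satisfy $P_{m+1}(J_k)=P_{m+1}(J_l)$. By \eqref{eq:markov} and
\eqref{eq:nosplit}, we may set
\[
 B=P_m(J_{k+1})=P_m(J_{l+1}),\qquad
 A=P_{m+1}(J_{k+1})=P_{m+1}(J_{l+1}).
\]
By Lemma~\ref{lem:markov}, $J_k$ and $J_l$ lie in the same component $S$
of $f^{-1}(B)$.

Let $V$ be the set of critical values of $f$ in $B$. We show that
$V\subset A$. A point $v\in V$ lies in the essential piece
$P_n(J_{k+1})$, so it is active. Hence $v\in P_{m+1}(J_i)$ for some
$i\ge k_0$. Then $P_m(J_i)=B$, and \eqref{eq:nosplit} gives
$P_{m+1}(J_i)=A$. Thus $v\in A$.

Since $A\subset B$ are simply connected and $V\subset A$ is finite, the
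inclusion $A\setminus V\to B\setminus V$ is surjective on fundamental
groups. The preimage of $A\setminus V$ under the connected covering
$f:S\setminus f^{-1}(V)\to B\setminus V$ is therefore connected, and so
is $S\cap f^{-1}(A)$. Hence $J_k$ and $J_l$ lie in one component of
$f^{-1}(A)$. Lemma~\ref{lem:markov} gives $P_{m+2}(J_k)=P_{m+2}(J_l)$,
which proves the claim.

Now take two different visits $k,l\ge k_0$ to an essential piece of depth
$n$. By the claim, $P_m(J_k)=P_m(J_l)$ for all $m\ge n$. On the other hand,
Lemma~\ref{lem:separation} gives a Jordan curve in $\Omega$ separating
$x_k$ from $x_l$, and this curve lies in $X_m$ for large $m$. This is a
contradiction.
\end{proof}

\subsection{The choice of pieces}

\begin{proposition}\label{prop:return}
Suppose that the orbit has bounded gaps. Then there are essential pieces
$P$, of arbitrarily large depth $n$, with the following properties.
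\begin{enumerate}
\item Any two visits to $P$ differ by more than $n/3$.
\item There is a visit $k$ to $P$ such that $k+n$ is a visit to $Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take any integer $L\ge n_0+g$ and set $m=n_0+L$. By
Lemma~\ref{lem:complexity}, $N(m)\ge L+1$. Choose $k_0$ so that
$P_{m+L+g}(J_k)$ is essential for all $k\ge k_0$. The sequence
$\bigl(P_m(J_k)\bigr)_{k\ge k_0}$ takes at least $L+1$ values, so one of
them appears for the first time at an index $s\ge k_0+L$. Thus
\begin{equation}\label{eq:new}
 P_m(J_s)\ne P_m(J_{s-r})\qquad(1\le r\le L).
\end{equation}
Set $k=s-L$. Choose $n$ with $m+L\le n<m+L+g$ such that $k+n$ is a visit to
$Q$, and set $P=P_n(J_k)$. Then $P$ is essential, (2) holds, and
$L\le n\le3L$.

Suppose that $i$ and $i+r$ are visits to $P$, with $1\le r\le L$.
Apply \eqref{eq:markov} to $J_i$ and $J_k$ with $t=L$, and to $J_{i+r}$
and $J_k$ with $t=L-r$. This gives
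\[
 P_m(J_s)=P_m(J_{i+L})=P_m(J_{s-r}),
\]
contrary to \eqref{eq:new}. So visits to $P$ differ by more than
$L\ge n/3$.
\end{proof}

\section{Two estimates in the hyperbolic metric}\label{sec:estimates}

This section involves no dynamics. For a hyperbolic domain
$V\subset\Chat$, let $\rho_V$ be the density of its hyperbolic metric of
curvature $-1$, and let $\Area_V(E)$ be the hyperbolic area of $E\cap V$.
By the Schwarz--Pick lemma, $\rho_V$ decreases when $V$ is enlarged, and
holomorphic coverings are local isometries. By the Gauss--Bonnet formula,
the sphere with $q\ge3$ punctures has area $2\pi(q-2)$.

For a compact set $E\subset V$, the \textbf{capacity} of $E$ in $V$ is
\[
 \capa(E,V)=\inf_u\int_V|\nabla u|^2\,dx\,dy<\infty ,
\]
where $u$ ranges over the \emph{test functions}: smooth functions with
compact support in $V$ such that $u\ge1$ on $E$. Allowing Lipschitz
functions gives the same infimum. When $V\setminus E$ is an annulus
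surrounding $E$, the capacity is the reciprocal of its modulus.
The capacity increases with $E$ and decreases when $V$ is enlarged.
If $h:S\to V$ is a proper holomorphic map of degree $D$, then composing
test functions with $h$ gives
\begin{equation}\label{eq:cap-pullback}
 \capa(E,S)\le D\capa(h(E),V)
\end{equation}
for every compact set $E\subset S$. No assumption on the topology of $S$
is needed.

The first lemma is a length--area estimate. A sharper form of its last
step is \cite[Lemma~3]{Drach}.

\begin{lemma}\label{lem:length-area}
Let $P$ be a simply connected hyperbolic domain, let $S\subset P$ be a
domain with $\Area_P(S)<\infty$, and let $E\subset S$ be a continuum. Then
\[
 \capa(E,P)\le18\Bigl(1+\sqrt{\Area_P(S)\,\capa(E,S)}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $u$ be a test function for $E$ in $S$, extended by zero. The coarea
formula and the Cauchy--Schwarz inequality give
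\[
 \int_0^1\length_P\{u=s\}\,ds
 \le\int_S|\nabla u|\,\rho_P\,dx\,dy
 \le\ell:=\Bigl(\Area_P(S)\int_S|\nabla u|^2\,dx\,dy\Bigr)^{1/2}.
\]
By Sard's theorem, some regular value $s\in(0,1)$ has a level set of
hyperbolic length at most $\ell$. This level set is a finite union of
disjoint Jordan curves, and it separates $E$ from the connected set
$\Chat\setminus P$. By (T2), one of these curves, $\gamma$, bounds a closed
disk $B$ with $E\subset B\subset P$.

The function $v=\max\{0,\,1-\dist_P(\cdot,B)\}$ is Lipschitz, has compact
support in $P$, and equals one on $E$. Its hyperbolic gradient has norm at
most one and vanishes outside the closed $1$-neighborhood of $\gamma$.
That neighborhood is covered by at most $\ell+1$ closed hyperbolic disks of
radius $2$, each of area $4\pi\sinh^2 1<18$. Since the Dirichlet integral
is conformally invariant, $\capa(E,P)\le18(1+\ell)$. Now take the infimum
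over $u$.
\end{proof}

The second lemma says that the area of a compact set grows at most
linearly with the number of punctures. The comparison of metrics in its
proof also appears in the proof of \cite[Lemma~4.1]{Ye}.

\begin{lemma}\label{lem:punctures}
Let $K$ be a compact subset of a hyperbolic domain $Q$. There is a
constant $C_0=C_0(K,Q)$ such that, for every finite set $Z\subset\Chat$,
\[
 \Area_{Q\setminus Z}(K)\le C_0(1+\#Z).
\]
\end{lemma}

\begin{proof}
Let $Y_0$ be the sphere punctured at three points outside $Q$. Choose
$\delta>0$ so that $Q$ contains the $\delta$-neighborhood of $K$ in the
hyperbolic metric of $Y_0$. Set $r=\tanh(\delta/2)$ and $Y=Y_0\setminus Z$.

For $z\in K\setminus Z$, let $\varphi:\mathbb D\to Y$ be a universal
covering with $\varphi(0)=z$. As a map into $Y_0$, $\varphi$ does not
increase hyperbolic distances. Hence it maps $\{|\zeta|<r\}$ into
$Q\setminus Z$, and the Schwarz--Pick lemma gives
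$\rho_{Q\setminus Z}(z)\le r^{-1}\rho_Y(z)$. The total area of $Y$ is at
most $2\pi(1+\#Z)$, so we may take $C_0=2\pi r^{-2}$.
\end{proof}

\section{Complex bounds and the main theorem}\label{sec:bounds}

We now combine the preceding sections. For a piece $P$ with at least one
visit, set
\[
 w(P)=\sup\{\capa(J_k,P):J_k\subset P\}.
\]
By \eqref{eq:compact}, every $J_k\subset Q$ lies in $K$. Hence
$w(Q)\le\capa(K,Q)<\infty$.

\begin{lemma}\label{lem:transfer}
Let $S$ be the pullback of a piece $P$ of depth $n$ along
$J_k,\ldots,J_{k+t}$, and suppose that $P$ has at most $M$ visits in
$[k,k+t]$. Then
\[
 \capa(J_k,S)\le\Delta^Mw(P),\qquad
 w\bigl(P_{n+t}(J_k)\bigr)\le\Delta^Mw(P).
\]
\end{lemma}

\begin{proof}
Let $J_l\subset P_{n+t}(J_k)$. By Lemma~\ref{lem:markov},
$J_l\subset S\subset P_{n+t}(J_k)$. Lemma~\ref{lem:degree} and
\eqref{eq:cap-pullback} then give
\[
 \capa\bigl(J_l,P_{n+t}(J_k)\bigr)\le\capa(J_l,S)
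 \le\Delta^M\capa(J_{l+t},P)\le\Delta^Mw(P).\qedhere
\]
\end{proof}

\subsection{The area estimate}

The next proposition is the main step of the proof.

\begin{proposition}\label{prop:area}
Suppose that the orbit has bounded gaps. There is a constant $C_1$ with
the following property. Let $P$ be an essential piece of depth
$n\ge\max\{g,n_1\}$ whose visits differ by more than $n/3$. Then every
$J_k\subset P$ lies in a domain $S\subset P$ such that
\[
 \capa(J_k,S)\le\Delta^7w(P),\qquad \Area_P(S)\le C_1 .
\]
\end{proposition}

\begin{proof}
Let $t$ be the least integer such that $t\ge2n$ and $k+t$ is a visit to
$P$. It exists because $P$ is essential. Let $S$ be the pullback of $P$
along $J_k,\ldots,J_{k+t}$. Then $S\subset P_{n+t}(J_k)\subset P$.
There are at most six visits to $P$ in $[k,k+2n)$, and hence at most seven
in $[k,k+t]$. Lemma~\ref{lem:transfer} gives the first inequality.

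For the second, let $Z$ be the union of the images of the critical values
of $f$ under $f^0,\ldots,f^{2n-1}$. Then $\#Z\le2nb$, and $Z$ contains the
critical values of $f^j$ for every $j\le2n$. Set
\[
 I=\{j: n\le j<2n,\ J_{k+j}\subset Q\}.
\]
Since the gaps are bounded, $\#I\ge\lfloor n/g\rfloor\ge n/(2g)$.

Fix $j\in I$, and let $T$ be the pullback of $Q$ along
$J_k,\ldots,J_{k+j}$. By Lemma~\ref{lem:markov} and \eqref{eq:compact},
\[
 T\subset P_j(J_k)\subset P,\qquad
 f^j(S)\subset P_{n+t-j}(J_{k+j})\subset K\subset Q .
\]
In particular, $S\subset T$. Set $T'=T\setminus f^{-j}(Z)$. Then
$\rho_P\le\rho_{T'}$ on $T'$, and $f^j:T'\to Q\setminus Z$ is a covering,
hence a local isometry. By Lemma~\ref{lem:degree}, $f^j$ is at most
$\Delta^7$-to-one on $S$. As $f^{-j}(Z)$ is finite, we obtain
\[
 \Area_P(S)\le\Area_{T'}(S)
 \le\Delta^7\Area_{Q\setminus Z}\bigl(f^j(S)\bigr).
\]

The surface $Q\setminus Z$ is the same for all $j\in I$. The sets $f^j(S)$,
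$j\in I$, lie in $K$, and by Lemma~\ref{lem:degree} they cover each point
at most seven times. Summing over $I$ and applying
Lemma~\ref{lem:punctures}, we get
\[
 \frac{n}{2g}\Area_P(S)
 \le7\Delta^7\Area_{Q\setminus Z}(K)
 \le7\Delta^7C_0(1+2nb)\le21\Delta^7C_0\,bn .
\]
The depth $n$ cancels, and we may take $C_1=42\Delta^7C_0\,bg$.
\end{proof}

\subsection{Complex bounds}

\begin{proposition}\label{prop:bounds}
There are a constant $C_2$ and pieces $P$ of arbitrarily large depth,
each with at least one visit, such that $w(P)\le C_2$.
\end{proposition}

\begin{proof}
Suppose first that the orbit does not have bounded gaps. Recall that $Q$
has infinitely many visits. So there are intervals $[k,k+t]$, with $t$
arbitrarily large, in which $k+t$ is the only visit to $Q$.
Lemma~\ref{lem:transfer} gives $w(P_t(J_k))\le\Delta w(Q)$, as required.

Suppose now that the orbit has bounded gaps. Let $P$ be a piece given by
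Proposition~\ref{prop:return}, of depth $n\ge\max\{g,n_1\}$. By part~(2) of
that proposition and Lemma~\ref{lem:transfer},
$w(P)\le\Delta^{n+1}w(Q)<\infty$. For each $J_k\subset P$, apply
Lemma~\ref{lem:length-area} with $E=J_k$ and with the domain $S$ of
Proposition~\ref{prop:area}. Taking the supremum over $k$ gives
\[
 w(P)\le18+18\sqrt{C_1\Delta^7w(P)}
 \le18+162\,C_1\Delta^7+\tfrac12w(P).
\]
Since $w(P)$ is finite, $w(P)\le36+324\,C_1\Delta^7$.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:reduction}, we have to show that $J_0=\{x_0\}$.
Let $P$ be a piece of depth $m$ given by Proposition~\ref{prop:bounds}, and
let $t$ be its first visit. Lemma~\ref{lem:transfer}, with $k=0$ and $M=1$,
gives $\capa(J_0,P_{m+t}(J_0))\le\Delta C_2$. Since $m$ can be arbitrarily
large and the pieces $P_n(J_0)$ decrease,
\begin{equation}\label{eq:final}
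 \capa\bigl(J_0,P_n(J_0)\bigr)\le\Delta C_2\qquad\text{for all }n\ge0.
\end{equation}

Suppose that $J_0\ne\{x_0\}$. Choose coordinates with $x_0=0$, and choose
$r_0>0$ so that neither $J_0$ nor $X$ lies in $\{|z|\le r_0\}$.
Let $0<\varepsilon<r_0$. The disk $\{|z|<\varepsilon\}$ meets $\Omega$, so
it meets $X_n$ for large $n$. For such $n$, both continua $J_0$ and $X_n$
meet every circle $|z|=r$ with $\varepsilon<r<r_0$.

Let $u$ be a test function for $J_0$ in $P_n(J_0)$, extended by zero.
On each of these circles $u$ takes the value $0$ and a value at least $1$.
By the Cauchy--Schwarz inequality,
$\int_0^{2\pi}u_\theta^2\,d\theta\ge1/(2\pi)$. Therefore
\[
 \int|\nabla u|^2\,dx\,dy
 \ge\int_\varepsilon^{r_0}\!\int_0^{2\pi}u_\theta^2\,d\theta\,\frac{dr}{r}
 \ge\frac1{2\pi}\log\frac{r_0}{\varepsilon}.
\]
For small $\varepsilon$ this contradicts \eqref{eq:final}.
\end{proof}

\begin{remark}
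The parabolic case needs only Lemma~\ref{lem:limit} and the curve $\gamma$
in Lemma~\ref{lem:core}. For a polynomial and its basin of infinity, one
may omit both, take for $X$ the closed exterior of a large circle, and
read $S=P_{n+t}(J_k)$ in Lemma~\ref{lem:markov}. The rest of the argument
is then a proof of the theorem of~\cite{KS,QY} on wandering components
of polynomial Julia sets.
\end{remark}

\begin{thebibliography}{PRW}

\bibitem[Bea]{Beardon}
A.~F.~Beardon,
\emph{Iteration of Rational Functions},
Graduate Texts in Mathematics, vol.~132, Springer, New York, 1991.

\bibitem[BH]{BH}
B.~Branner and J.~H.~Hubbard,
\emph{The iteration of cubic polynomials. Part II: Patterns and parapatterns},
Acta Mathematica \textbf{169} (1992), 229--325.

\bibitem[CPT]{CPT}
G.~Cui, W.~Peng, and L.~Tan,
\emph{On the topology of wandering Julia components},
Discrete and Continuous Dynamical Systems \textbf{29} (2011), 929--952.

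\bibitem[Dra]{Drach}
K.~Drach,
\emph{A hyperbolic area proof of the Kahn--Lyubich Covering Lemma and its
generalization},
arXiv:2611.17326 (2026).

\bibitem[DPU]{DPU}
K.~Drach, L.~Pardo-Sim\'on, and B.~U\v{c}akar,
\emph{Bounded-orbit wandering domains do not exist},
arXiv:2609.30103 (2026).

\bibitem[GXY]{GXY}
Y.~Gao, L.~Xu, and L.~Yang,
\emph{Non-recurrent rational maps with disconnected Julia set},
Nonlinearity \textbf{39} (2026), 045004.

\bibitem[KL]{KL}
J.~Kahn and M.~Lyubich,
\emph{The Quasi-Additivity Law in conformal geometry},
Annals of Mathematics (2) \textbf{169} (2009), 561--593.

\bibitem[KS]{KS}
O.~Kozlovski and S.~van Strien,
\emph{Local connectivity and quasi-conformal rigidity of non-renormalizable
polynomials},
Proceedings of the London Mathematical Society (3) \textbf{99} (2009), 275--296.

\bibitem[KSS]{KSS}
O.~Kozlovski, W.~Shen, and S.~van Strien,
\emph{Rigidity for real polynomials},
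Annals of Mathematics (2) \textbf{165} (2007), 749--841.

\bibitem[McM]{McMullen}
C.~T.~McMullen,
\emph{Automorphisms of rational maps},
in \emph{Holomorphic Functions and Moduli I},
Springer, New York, 1988, pp.~31--60.

\bibitem[Mil]{Milnor}
J.~Milnor,
\emph{Dynamics in One Complex Variable}, third edition,
Annals of Mathematics Studies, vol.~160,
Princeton University Press, Princeton, NJ, 2006.

\bibitem[MH]{MH}
M.~Morse and G.~A.~Hedlund,
\emph{Symbolic dynamics},
American Journal of Mathematics \textbf{60} (1938), 815--866.

\bibitem[New]{Newman}
M.~H.~A.~Newman,
\emph{Elements of the Topology of Plane Sets of Points}, second edition,
Cambridge University Press, Cambridge, 1951.

\bibitem[PT]{PT}
K.~Pilgrim and L.~Tan,
\emph{Rational maps with disconnected Julia set},
Ast\'erisque \textbf{261} (2000), 349--384.

\bibitem[PRW]{PRW}
N.~Prochorov, L.~Rempe, and J.~Waterman,
\emph{Absence of bounded-orbit wandering domains},
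arXiv:2609.28279 (2026).

\bibitem[QY]{QY}
W.~Qiu and Y.~Yin,
\emph{Proof of the Branner--Hubbard conjecture on Cantor Julia sets},
Science in China Series A: Mathematics \textbf{52} (2009), 45--65.

\bibitem[Sul]{Sullivan}
D.~Sullivan,
\emph{Quasiconformal homeomorphisms and dynamics I: Solution of the
Fatou--Julia problem on wandering domains},
Annals of Mathematics (2) \textbf{122} (1985), 401--418.

\bibitem[Ye]{Ye}
Z.~Ye,
\emph{Hyperbolic area of Fatou components and new proofs of
no-wandering-domain theorems},
arXiv:2609.23834 (2026).

\bibitem[Zen]{Zeng}
J.~Zeng,
\emph{Wandering exposed Julia components of rational maps},
arXiv:2610.31055 (2026).

\end{thebibliography}
\end{document}
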